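# Transcendental Turán densities of single hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge3$ we construct a single $r$-uniform hypergraph whose Turán density is transcendental. In fact we construct infinitely many whose densities are algebraically independent. One ingredient is a transfer theorem: for every finite forbidden family there is a single hypergraph whose Turán density is an explicit algebraic function of the density of the family.

## 1. Introduction

The Turán density of a family $\mathcal F$ of $r$-graphs is $\pi(\mathcal F)=\lim_n \mathrm{ex}(n,\mathcal F)/\binom nr$. Forbidden families are nonempty and their members have at least one edge. Let $\Pi_1^{(r)}$ and $\Pi_{\rm fin}^{(r)}$ be the sets of Turán densities of single $r$-graphs and of finite families.

**Known results.** For finite families, Baber and Talbot [3] and Pikhurko [11] found irrational densities. Liu and Pikhurko [10] found densities of arbitrarily large algebraic degree, and Li, Liu and Liu [9] found transcendental ones.

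Baber and Talbot asked whether a *single* hypergraph can have irrational density. Yan and Peng [15] answered this by showing that $K_4^3$ together with a disjoint edge has Lagrangian density $\sqrt3/3$, so that $\sqrt3/3\in\Pi_1^{(3)}$. Further examples are due to Wu [13] and to Kamčev, Letzter and Pokrovskiy [6]. Ai, Ding, Liu and Yang [1] showed that $\Pi_1^{(r)}$ contains algebraic numbers of arbitrarily large degree. The strongest result we know is that of Xiao and Yang [14]: for every $r\ge3$, every real number field is generated by an element of $\Pi_1^{(r)}$. All these densities of single hypergraphs are algebraic.

**New results.**

**Theorem 1.** For every $r\ge3$ there are $r$-graphs $F_1,F_2,\dots$ such that $\pi(F_1),\pi(F_2),\dots$ are algebraically independent over $\mathbb Q$. In particular, each $\pi(F_i)$ is transcendental.

To our knowledge, no single hypergraph of any uniformity was previously known to have transcendental Turán density.

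Fix $r$, write $(t)_j=t(t-1)\cdots(t-j+1)$, and put
$$
f_t(\alpha)=\max_{0\le y\le1}\Big[\alpha y^r+\sum_{j=1}^r\binom rj\frac{(t)_j}{t^j}(1-y)^jy^{r-j}\Big].
$$
For $r=3$, the value of Yan and Peng is $f_2(0)$.

**Theorem 2.** Let $s\ge r\ge3$, and let $t$ be sufficiently large in terms of $r$ and $s$. For every family $\mathcal F$ of $r$-graphs with at most $s$ vertices each, there is a single $r$-graph $F$ with $\pi(F)=f_t(\pi(\mathcal F))$.

**Corollary 3.** Fix $r\ge3$.

- (a) The fields generated by $\Pi_1^{(r)}$ and by $\Pi_{\rm fin}^{(r)}$ have the same algebraic closure in $\mathbb C$.
- (b) No algorithm decides whether two given $r$-graphs have the same Turán density.

Li and Liu [8] proved (b) for $r=3$, and its analogue for finite families for all $r\ge3$.

Section 3 proves Theorem 2. Sections 4 and 5 construct finite families with algebraically independent densities. They do not use the transcendence theorem of [9], which we quote from its description in [8].

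**Sources of ideas.** Categorical products are used to obtain single forbidden hypergraphs in [8] and [14]. In particular, Xiao and Yang prove a conversion theorem for extremal classes of bounded chromatic number that satisfy an additional decoding hypothesis. Theorem 2 needs no such hypotheses. We borrow their use of random cliques, and our Step 2 is a version of their one-coordinate lemma, in the spirit of [5]. The spectral estimates follow [2]. Pair-covering extensions go back to Sidorenko [12]. Encoding data in the links of special vertices, and locating those vertices by bounded witnesses, also appear in [8].

## 2. Preliminaries

A *weighting* of an $r$-graph $G$ is a probability vector $x$ on $V(G)$. We use the normalised Lagrangian
$$
\lambda(G,x)=r!\sum_{e\in G}\prod_{v\in e}x_v,\qquad \lambda(G)=\max_x\lambda(G,x).
$$
Thus $\lambda(G,x)$ is the probability that $r$ independent samples from $x$ form an edge. Edgeless $r$-graphs have Lagrangian $0$.

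We call $G$ *$\mathcal F$-hom-free* if no member of $\mathcal F$ has a homomorphism to $G$. We say that $G$ *covers pairs* if every two vertices lie in a common edge. To *cover* a pair means to add an edge consisting of that pair and $r-2$ new vertices.

We use four standard facts.

**(P1)** $\pi(\mathcal F)=\sup\{\lambda(G):G\text{ is }\mathcal F\text{-hom-free}\}$. See [7, Sections 2–3].

**(P2)** Every $r$-graph with an edge has a subgraph that covers pairs and has the same Lagrangian [4].

**(P3)** If $M\ge r$ and $G$ has no complete subgraph $K_M$ on $M$ vertices, then $\lambda(G)\le1-\binom Mr^{-1}$. To see this, sample $M$ vertices and take a union bound.

Call two reals *interalgebraic* if each is algebraic over the field generated by the other.

**(P4)** If $f$ is an injective real function whose graph is semialgebraic over $\mathbb Q$, then $x$ and $f(x)$ are interalgebraic. Indeed, each of the two numbers is the unique solution of a semialgebraic condition over the field generated by the other. By the Tarski–Seidenberg theorem, taking a maximum over a compact set preserves semialgebraicity, provided the set is also semialgebraic over $\mathbb Q$.

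## 3. From a finite family to a single hypergraph

Let $G^{+t}$ be obtained from $G$ by adding $t$ new vertices and all $r$-sets that contain at least one of them.

**Lemma 4.** Let $t\ge r$ and $0\le\beta<1$.

- (a) If $|S|\le t$ and $\lambda(H-S)\le\beta$, then $\lambda(H)\le f_t(\beta)$.
- (b) The supremum of $\lambda(G^{+t})$ over $\mathcal F$-hom-free $G$ is $f_t(\pi(\mathcal F))$.
- (c) The function $f_t$ is strictly increasing on $[0,1)$, and $\beta$ and $f_t(\beta)$ are interalgebraic.
- (d) For fixed $\beta$, we have $t(1-f_t(\beta))\to\binom r2$ as $t\to\infty$.

*Proof.* (a) Let $y$ be the weight outside $S$. Edges disjoint from $S$ contribute at most $\beta y^r$. By Maclaurin's inequality, edges with $j\ge1$ vertices in $S$ contribute at most
$$
r!\binom tj\Big(\frac{1-y}t\Big)^j\frac{y^{r-j}}{(r-j)!},
$$
which is the $j$th summand in $f_t$.

(b) The upper bound is (a). For the lower bound, give each new vertex weight $(1-y)/t$, and give $G$ an optimal weighting scaled by $y$. Split every vertex of $G$ into many clones of equal weight. This preserves hom-freeness and makes the estimates in (a) asymptotically tight, with $\beta=\lambda(G)$. Now apply (P1).

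(c) The value at $y=0$ is $\lambda(K_t)$, and $\lambda(K_t)<\lambda(K_{t+1})\le f_t(0)$ by (a). So every maximiser has $y>0$, which gives strict monotonicity. Apply (P4).

(d) We have
$$
1-f_t(\beta)=\min_y\Big[(1-\beta)y^r+\sum_{j=1}^r\binom rj\Big(1-\frac{(t)_j}{t^j}\Big)(1-y)^jy^{r-j}\Big].
$$
Taking $y=0$ gives the upper bound $(1+o(1))\binom r2/t$. Hence the minimising $y$ tends to $0$, and the term $j=r$ gives a matching lower bound. ∎

### The hypergraph $F$

We now prove Theorem 2. Put $\alpha=\pi(\mathcal F)$, $\delta=1/(100s)$ and $M=100s^2$. Let $N$ be the least multiple of $M$ such that $D:=N-1\ge(1-\delta)t$. We require
$$
t\ge400s\qquad\text{and}\qquad f_N\Big(1-\tbinom Mr^{-1}\Big)\le f_t(0).\tag{1}
$$
Since $N/t\to1-\delta$, Lemma 4(d) shows that (1) holds for all large $t$. Note that $D\ge3/\delta$.

Call an $r$-graph $H$ *robust* if:

- **(R1)** for every set $S$ of at most $t$ vertices, some member of $\mathcal F$ has a homomorphism to $H-S$;
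- **(R2)** $H$ contains $N/M$ vertex-disjoint copies of $K_M$.

Let $H_1,\dots,H_m$ list all robust $r$-graphs with at most $N+s^{t+2}$ vertices, up to isomorphism. The list contains $K_{N+t+s}$. Repeating an entry if necessary, assume $m\ge2$.

Their *product* has vertex set $\prod_iV(H_i)$. An $r$-set is an edge of the product if its projection to each $H_i$ is an edge. **Let $F$ be obtained from the product by covering every pair of vertices that differ in all coordinates.**

### The upper bound

Suppose $\lambda(H)>f_t(\alpha)$. We show that $F$ has a homomorphism to $H$. By (P2) we may assume that $H$ covers pairs.

Lemma 4(a) and (P1) show that $H$ satisfies (R1). If (R2) failed, deleting a maximal collection of disjoint copies of $K_M$ would remove fewer than $N$ vertices and leave no $K_M$. Then (P3), Lemma 4(a) and (1) would give $\lambda(H)\le f_t(0)$, a contradiction. So $H$ is robust.

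Next we find a small robust subgraph. Build a tree of sequences, starting from the empty sequence. At a node $(v_1,\dots,v_j)$ with $j\le t$, choose a homomorphic image of a member of $\mathcal F$ in $H-\{v_1,\dots,v_j\}$. If $j<t$, create a child $(v_1,\dots,v_j,v)$ for each vertex $v$ of this image.

If a set meets all the chosen images, then following a branch finds $t+1$ distinct vertices in it. So the union of the images satisfies (R1), and it has at most $s+\dots+s^{t+1}\le s^{t+2}$ vertices. Adding the cliques from (R2) shows that $H$ contains some $H_i$.

Project the product to this copy of $H_i$. Two vertices that differ in all coordinates have distinct images, and these images lie in an edge of $H$. So the projection extends to a homomorphism $F\to H$. By (P1), $\pi(F)\le f_t(\alpha)$.

### The lower bound

By Lemma 4(b) and (P1), it suffices to show that there is no homomorphism $\varphi:F\to G^{+t}$ with $G$ being $\mathcal F$-hom-free. Suppose there is one.

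Name the added vertices $1,\dots,t$. A vertex of the product has *colour* $c$ if $\varphi$ sends it to $c$, and is *uncoloured* if $\varphi$ sends it into $G$. Then:

- **(i)** two vertices of the same colour agree in some coordinate;
- **(ii)** no member of $\mathcal F$ has a homomorphism to the uncoloured part of the product.

Let $W_i\subseteq V(H_i)$ be the union of the cliques from (R2), so $|W_i|=N$. Give $\Omega=\prod_iW_i$ the uniform measure $\mu$. Let $u_c$ be the indicator of colour $c$ on $\Omega$, and put $a_c=\mathbb E u_c$.

Independently for each $i$, choose one of the cliques in $W_i$ uniformly and order it uniformly. This gives points $z^1,\dots,z^M$, each uniform on $\Omega$, that span a clique in the product. By (ii), fewer than $s$ of them are uncoloured. Therefore
$$
1-\delta\le\sum_ca_c\le1.\tag{2}
$$

Let $\mathsf T$ be the operator on $L^2(\Omega)$ that averages a function over the points differing from the given point in all coordinates. It is a tensor product of operators with eigenvalue $1$ on constants and $-1/D$ on functions of mean zero. So it acts as $(-1/D)^j$ on level $j$ of the orthogonal product decomposition of $L^2(\Omega)$.

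Suppose every point of a set $B$ agrees in some coordinate with every point of a set $B'$. Then
$$0=\langle1_B,\mathsf T1_{B'}\rangle\ge\mu(B)\mu(B')-\sqrt{\mu(B)\mu(B')}/D,$$
and so
$$
\mu(B)\mu(B')\le D^{-2}.\tag{3}
$$
The same holds in a product of fewer factors. In particular, (i) gives $a_c\le1/D$.

**Step 1: almost all weight is on level one.** Put
$$w_i=\sum_c\operatorname{Var}\big(\mathbb E[u_c\mid x_i]\big),\qquad w(I)=\sum_{i\in I}w_i.$$
By (i),
$$
0=\langle u_c,\mathsf Tu_c\rangle\ge a_c^2-\frac1D\sum_i\operatorname{Var}\big(\mathbb E[u_c\mid x_i]\big)-\frac{a_c}{D^3}.
$$
Summing over $c$, and using (2) and Cauchy–Schwarz, gives
$$
w([m])\ge D(1-\delta)^2/t-D^{-2}\ge1-4\delta.\tag{4}
$$

**Step 2: one coordinate carries almost all of it.** Write $u=(u_1,\dots,u_t)$. For $I\subseteq[m]$, let $U=\mathbb E[u\mid x_I]$ and $V=\mathbb E[u\mid x_{I^c}]$. These random vectors are independent. Each has nonnegative entries with sum at most $1$.

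At any point of $\Omega$, the vector $u$ vanishes outside some coordinate $c$. Let $U',V'$ be $U,V$ with that coordinate deleted. Then
$$
\|U\|^2\|V\|^2\le U_c^2V_c^2+\|U'\|^2+\|V'\|^2\le\langle U,V\rangle+\|u-U-V\|^2.
$$
Now take expectations. We have $\mathbb E\langle u,U\rangle=\mathbb E\|U\|^2\ge w(I)$, and likewise for $V$ and $I^c$. Also $\mathbb E\langle U,V\rangle=\sum_ca_c^2\le1/D$. Hence
$$
w(I)\,w(I^c)\le1-w([m])+3/D\le5\delta.\tag{5}
$$

If every $w_i$ were at most $1/4$, some $I$ would have $1/4\le w(I)\le1/2$. Then $w(I)w(I^c)\ge1/16$ by (4), contradicting (5). So, after relabelling, $w_1>1/4$. Applying (5) with $I=\{1\}$ and then (4) gives $w_1\ge1-24\delta$.

**Step 3: an uncoloured member of $\mathcal F$.** Let $\Omega'=\prod_{i\ge2}W_i$. For every $v\in V(H_1)$, including those outside $W_1$, let $b_{c,v}$ be the proportion of $z\in\Omega'$ for which $(v,z)$ has colour $c$. Let $b_c=\max_vb_{c,v}$, attained at $v_c$.

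We have $\operatorname{Var}(\mathbb E[u_c\mid x_1])\le a_cb_c\le b_c/D$. Therefore $\sum_cb_c\ge Dw_1\ge(1-25\delta)t$, and so at most $50\delta t$ colours have $b_c<1/2$.

For $v\ne v_c$, property (i) and inequality (3) in $\Omega'$ give $b_{c,v}b_c\le D^{-2}$. Thus $b_{c,v}\le1/D$ always, and $b_{c,v}\le2/D^2$ if $b_c\ge1/2$. Every $v$ outside $S=\{v_1,\dots,v_t\}$ therefore satisfies
$$
\sum_cb_{c,v}\le\frac tD\Big(50\delta+\frac2D\Big)\le\frac{51\delta}{1-\delta}<\frac1s.\tag{6}
$$

By (R1), some $F_0\in\mathcal F$ has a homomorphism $\psi$ to $H_1-S$. Assume $V(F_0)\subseteq[s]$. Send each $j\in V(F_0)$ to the random point $z^j$ with its first coordinate replaced by $\psi(j)$. This is always a homomorphism to the product. By (6) and a union bound, its whole image is uncoloured with positive probability. This contradicts (ii), and Theorem 2 is proved. ∎

## 4. A quadratic problem with transcendental optimum

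Fix $d\ge1$. We label the pairs of $\mathbb N=\{0,1,\dots\}$ in such a way that local conditions determine a very sparse set of marked positions.

### The labelling

Define three increasing maps on $\mathbb N$ by
$$
g_1(a)=a+1,\qquad g_2(a)=4a+4,\qquad g_3(0)=7,\quad g_3(a+1)=g_2(g_3(a)).
$$
By induction, $a<g_1(a)<g_2(a)<g_3(a)$, and $g_\nu(a)\equiv a+1\pmod3$ for each $\nu$. If $b=g_\nu(a)$, we call $a$ a *parent* of $b$.

Put $N_0=0$ and $N_{i+1}=g_3(N_i)$. Since $g_3(a)\ge4^a$, we have $N_{i+1}/N_i\to\infty$. Give $N_i$ the *mark* $i\bmod d$. All other integers are unmarked. The *state* $\sigma(b)$ records:

- the residue of $b$ modulo $12$;
- which of $g_1,g_2,g_3$ have $b$ in their image;
- the mark of $b$, or that $b$ is unmarked.

Give the pair $\{a,g_\nu(a)\}$ the label $(\nu,\sigma(g_\nu(a)))$, and give all other pairs the label $0$. Let $\Sigma$ be the finite set of labels used.

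A *labelled graph* is a vertex set with a label from $\Sigma$ on every pair and a possibly empty set of *roots*. Pairs with nonzero labels are *links*, and links with $\nu=1$ are *steps*. An *embedding* is an injection that preserves all labels and sends roots to roots. Let $\mathbf N$ be the labelled graph on $\mathbb N$ just defined, with the single root $0$.

Let $\mathcal K$ be the class of finite labelled graphs in which every induced subgraph on at most $\ell=2200$ vertices embeds in $\mathbf N$.

A member of $\mathcal K$ has at most one root. Each vertex lies in at most six links and at most two steps, and the root lies in at most one step. So the component of the root in the graph of steps is a path starting at the root. Also, $\mathcal K$ contains every initial segment of $\mathbf N$ together with any number of further vertices lying in no links, since such a labelled graph embeds in $\mathbf N$.

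**Lemma 5.** Let $v_0v_1\dots v_m$ be a path of steps in $\Gamma\in\mathcal K$, with $v_0$ the root. Then each pair $v_iv_j$ has the same label as $\{i,j\}$ has in $\mathbf N$.

*Proof.* Let $i<j$, and assume by induction that the claim holds for all pairs among $v_0,\dots,v_{j-1}$. Let $I_q$ be the set of integers obtained from $i$ or $j$ by passing to a parent at most $q$ times. Put $I=I_6\cup\{0,\dots,\min(7,j)\}$. Then $|I|\le3^7+7\le\ell$, so $\{v_a:a\in I\}$ embeds in $\mathbf N$. Write $a'$ for the image of $v_a$. We must show that $\{i',j'\}$ and $\{i,j\}$ have the same label.

The root and the steps force $a'=a$ for $a\le\min(7,j)$. So we may assume $j\ge8$, and then $j'\ge8$ by injectivity.

Call $b\in I_4$ *faithful* if $\sigma(b')=\sigma(b)$, and $b'=g_\nu(a')$ whenever $b=g_\nu(a)$. The state records which parents exist, so the parents of $b'$ are then exactly the images of the parents of $b$. It therefore suffices to show that $i$ and $j$ are faithful.

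*Every $b\in I_4$ with $b<j$ is faithful.* This is clear for $b\le7$, so let $b\ge8$. By induction, the map $a\mapsto a'$ preserves labels on $I\setminus\{j\}$. A nonzero label determines the residues modulo $3$ of the two ends of the link. Applying this to $\{b-2,b-1\}$ and $\{b-1,b\}$ gives $(b-1)'\equiv b-1$, and then $b'\equiv b\pmod 3$.

If $b=g_\nu(a)$, then $\{a',b'\}$ has label $(\nu,\sigma(b))$. The residue shows that $b'$ is its larger end. So $b'=g_\nu(a')$ and $\sigma(b')=\sigma(b)$.

*The integer $j$ is faithful.* We know that $(j-2)'=(j-1)'-1$, and $\{(j-1)',j'\}$ is a step. So $j'=(j-1)'+1$, and $j'\equiv j\pmod{12}$. If $4\nmid j$, then neither $j$ nor $j'$ lies in the image of $g_2$ or $g_3$. Both are unmarked, and we are done.

Otherwise $j=g_2(a)$ with $a\ge1$. Since $j-1,\dots,j-4$ and $a$ are faithful,
$$
j'=(j-4)'+4=g_2((a-1)')+4=g_2(a').
$$
If $a$ is not in the image of $g_3$, then neither are $a'$, $j$ and $j'$, and we are done again.

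Finally, suppose $a=g_3(e-1)$, so that $j=g_3(e)$. Since $a$ and $e$ are faithful, $a'=g_3(e'-1)$, and hence $j'=g_3(e')$. The marks of $e$ and $e'$ agree, so those of $j$ and $j'$ agree. ∎

### The numbers $\gamma_h$

Fix $h\in\mathbb Z/d\mathbb Z$. Give a step *strength* $1$ if its label records the mark $h$, and strength $2$ otherwise. For a labelled graph in which every vertex lies in at most two steps, let $A$ be the adjacency operator of the steps, weighted by strength. Put $B=5I-A$. Since $\|A\|\le4$, we have $B\succeq I$.

On $\mathbf N$, define
$$
x^*=B^{-1}e_0=\sum_{i\ge0}5^{-i-1}A^ie_0,\qquad \gamma_h=x_0^*.
$$
The entries of $x^*$ increase with the strengths. If all strengths were $2$, the solution would be $x_a=2^{-a-2}$. Hence
$$
5^{-a-1}\le x_a^*\le2^{-a-2},\qquad \sum_ax_a^*\le\tfrac12.\tag{7}
$$

**Lemma 6.** The $d$ numbers $\gamma_h$ are algebraically independent over $\mathbb Q$.

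*Proof.* We use Liouville's method. For $i\ge2$, reset to $2$ the strengths of all steps $\{b-1,b\}$ with $b\ge N_i$. Let $\tilde A$, $\tilde x$ and $\gamma_h^{(i)}$ be the resulting versions of $A$, $x^*$ and $\gamma_h$. The vector $\tilde x$ also satisfies (7).

Let $G_a$ be the $(a,a)$ entry of the inverse of the restriction of $5I-\tilde A$ to $\{a,a+1,\dots\}$. Then $G_a=1/4$ for $a\ge N_{i-1}$. The Schur complement formula gives
$$G_a=\frac1{5-\tilde A_{a,a+1}^2G_{a+1}}.$$
All $G_a$ are positive, so each application of this formula multiplies the denominator by at most $5$. Thus $\gamma_h^{(i)}=G_0$ is rational, with denominator at most $4\cdot5^{N_{i-1}}$.

Let $\{b-1,b\}$ be the first step whose strength was changed. Then $b=N_i$ if $i\equiv h\pmod d$, and $b\ge N_{i+1}$ otherwise. The resolvent identity gives $\gamma_h^{(i)}-\gamma_h=\langle\tilde x,(\tilde A-A)x^*\rangle$. So (7) yields
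$$
5^{-2b-1}\le\gamma_h^{(i)}-\gamma_h\le4^{-b}.\tag{8}
$$

Suppose a nonzero integer polynomial $P$ vanishes at $\gamma=(\gamma_h)_h$, and choose $P$ of least total degree. Then $\partial_hP(\gamma)\ne0$ for some $h$. Let $i\to\infty$ with $i\equiv h\pmod d$. By (8), the errors in the other coordinates are negligible compared with the error in coordinate $h$. Hence
$$
P(\gamma^{(i)})=\big(\partial_hP(\gamma)+o(1)\big)\big(\gamma_h^{(i)}-\gamma_h\big).
$$
For large $i$ this is nonzero and $O(4^{-N_i})$. But it is rational, with denominator at most $(4\cdot5^{N_{i-1}})^{d\deg P}$. This contradicts $N_i/N_{i-1}\to\infty$. ∎

### A stability inequality

Keep $h$ fixed. For a step label $c$, let $m_c$ be $5$ plus its strength. For every other label, including $0$, let $m_c=5$.

For a vector $x$ on a labelled graph, let $x_o$ be its value at the root, or $0$ if there is no root. Define
$$
Q_c(x)=\sum_{\{v,w\}\text{ labelled }c}x_vx_w\quad(c\ne0),\qquad
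Q_0(x)=-\tfrac12\|x\|_2^2-\sum_{c\ne0}Q_c(x).
$$
Then $\sum_cm_cQ_c(x)=-\frac12\langle x,Bx\rangle$. Write $\chi(vw)$ for the label of $vw$. On a finite labelled graph, every $\rho\in\mathbb R^\Sigma$ satisfies
$$
\sum_{\{v,w\}}\rho_{\chi(vw)}x_vx_w=\tfrac12\rho_0\Big(\sum_vx_v\Big)^2+\sum_c\rho_cQ_c(x).\tag{9}
$$
Let $Q_c^*=Q_c(x^*)$, computed in $\mathbf N$.

**Lemma 7.** Let $\Gamma\in\mathcal K$ and $x\in\mathbb R^{V(\Gamma)}$. If $\eta\in\mathbb R^\Sigma$ and $\|\eta\|_1\le1/28$, then
$$
x_o+\sum_c(m_c+\eta_c)Q_c(x)\le\frac{\gamma_h}2+\sum_c\eta_cQ_c^*+49\|\eta\|_1^2.
$$

*Proof.* By Lemma 5, we can glue $\Gamma$ to $\mathbf N$ by identifying the step component of the root with an initial segment. If $\Gamma$ has no root, take the disjoint union. Give all new pairs the label $0$.

In the resulting labelled graph, each vertex lies in at most twelve links and at most two steps, and $\mathbb N$ is a component of the graph of steps. Extend $x$ and $x^*$ by zero, and put $\Delta=\|x-x^*\|_2$. Then $Bx^*=e_0$ and $B\succeq I$, so
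$$
x_o-\tfrac12\langle x,Bx\rangle=\tfrac12\gamma_h-\tfrac12\langle x-x^*,B(x-x^*)\rangle\le\tfrac12\gamma_h-\tfrac12\Delta^2.
$$
Each quadratic form $Q_c$ has norm at most $7$, and $\|x^*\|_2\le1/2$. So $|Q_c(x)-Q_c^*|\le7(\Delta+\Delta^2)$. The lemma follows from
$$
7\|\eta\|_1(\Delta+\Delta^2)-\tfrac12\Delta^2\le7\|\eta\|_1\Delta-\tfrac14\Delta^2\le49\|\eta\|_1^2.\qquad∎
$$

## 5. Realising the quadratic problem by a finite family

Keep $d$ and $h$ fixed. We encode the labels in the links of special vertices. We use several cyclically shifted copies of the encoding, so that the linear terms in Lemma 7 cancel.

Let $k=\sum_cm_c$, and partition $\mathbb Z_k=\mathbb Z/k\mathbb Z$ into sets $C_c$ with $|C_c|=m_c$. Let $n$ be a sufficiently large integer. Take a set
$$S=\{s_i:i\in\mathbb Z_k\}\sqcup X,\qquad |X|=n-2k,$$
and fix distinct $p,q\in X$.

Let $\Gamma_j\in\mathcal K$, for $j\in\mathbb Z_k$, have disjoint vertex sets $W_j$, and put $W=\bigcup_jW_j$. The associated *model* is the $3$-graph on $S\sqcup W$ with the following edges.

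- **(E1)** All triples in $S$.
- **(E2)** All triples with two vertices in $S$ and one in $W$, except that $\{p,q,v\}$ is an edge only if $v$ is a root.
- **(E3)** All triples $\{s,v,w\}$ with $s\in X$ and with $v,w$ in different classes $W_j$.
- **(E4)** All triples $\{s_i,v,w\}$ with $v,w\in W_j$ and $i-j\in C_{\chi(vw)}$.

Let $\Lambda$ be the supremum of the Lagrangians of all models.

**Lemma 8.** If $n$ is sufficiently large, then:

- (a) every weighting of a model with value at least $\Lambda-n^{-3}$ gives positive weight to each vertex of $S$ and to each class $W_j$;
- (b) $\Lambda$ and $\gamma_h$ are interalgebraic.

*Proof.* Implied constants depend only on $k$. Write $e_2,e_3$ for the elementary symmetric polynomials.

Let $x$ be a weighting of a model $G$, and let $y_j$ be the weight of $W_j$. Let $z$ be the probability vector with the $n$ coordinates $x_s$ ($s\in S$) and $y_j$ ($j\in\mathbb Z_k$). Put
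$$\theta=x_px_q,\qquad \rho_{j,c}=\sum_{i\in j+C_c}x_{s_i}.$$
Summing over (E1)–(E4) gives
$$
\tfrac16\lambda(G,x)=e_3(z)-R(z)+\sum_jL_j,\tag{10}
$$
where
$$
R(z)=\theta\sum_jy_j+\Big(\sum_ix_{s_i}\Big)e_2\big((y_j)_j\big)+e_3\big((y_j)_j\big),
$$
$$
L_j=\theta x_{o_j}+\sum_{\{v,w\}\subseteq W_j}\rho_{j,\chi(vw)}x_vx_w.
$$
Here $x_{o_j}$ is the weight of the root of $\Gamma_j$, or $0$ if it has none.

On the simplex, $6e_3(z)=1-3\sum z_i^2+2\sum z_i^3$. Suppose $\max_iz_i\le1/4$, and let $\bar z$ be obtained by averaging $z$ within disjoint blocks of coordinates. In the Taylor expansion of $e_3$ at $\bar z$ the linear term vanishes, and we get
$$
e_3(z)\le e_3(\bar z)-\tfrac14\|z-\bar z\|_2^2.\tag{11}
$$

*The vector $z$ is nearly uniform.* Let $u$ be the uniform vector. Taking each $W_j$ to be a single vertex shows that
$$\Lambda\ge6e_3(u)-O(n^{-3})=1-O(1/n).$$
From now on assume $\lambda(G,x)\ge\Lambda-n^{-3}$. Three samples do not form an edge if they all equal one vertex of $S$, or all lie in one class $W_j$. So $\max_iz_i=O(n^{-1/3})$.

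We have $R\ge0$ and $\sum_jL_j=O(\max_iz_i^3)$. Hence (10) and (11) give
$$
\tfrac14\|z-u\|_2^2\le O(n^{-3})+O(\|z-u\|_\infty^3).
$$
Since $\|z-u\|_\infty=o(1)$, it follows that $\|z-u\|_2=O(n^{-3/2})$. So every coordinate of $z$ is $(1+o(1))/n$. This proves (a).

*Symmetrisation.* Obtain $\bar z$ from $z$ by replacing the $x_{s_i}$ by their mean $a$, and the $y_j$ by their mean $y$. Put $\varepsilon=\|z-\bar z\|_2=O(n^{-3/2})$ and $\eta_{j,c}=\rho_{j,c}/a-m_c$. Then
$$
\eta_{j,c}=O(n\varepsilon)=o(1),\qquad\sum_j\eta_{j,c}=0\ \text{ for every }c.
$$
Use (9), and apply Lemma 7 to the restriction of $(a/\theta)x$ to $W_j$. This gives
$$
L_j\le\tfrac12\rho_{j,0}y_j^2+\frac{\theta^2}a\Big(\frac{\gamma_h}2+\sum_c\eta_{j,c}Q_c^*+O(n^2\varepsilon^2)\Big).
$$
The terms involving $Q_c^*$ cancel when we sum over $j$, and $\theta^2/a=O(n^{-3})$.

Both $R$ and $\sum_j\rho_{j,0}y_j^2$ are cubic forms in at most $2k+2$ variables, each of size $O(1/n)$. Their first-order variations at $\bar z$ in the direction $z-\bar z$ vanish by cyclic symmetry. So each differs from its value at $\bar z$ by $O(\varepsilon^2/n)$. Define
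$$
\Phi_\gamma(\bar z)=e_3(\bar z)-R(\bar z)+\frac52kay^2+\frac{k\theta^2}{2a}\,\gamma.
$$
Then (10) and (11) give, for large $n$,
$$
\tfrac16\lambda(G,x)\le\Phi_{\gamma_h}(\bar z)-\tfrac14\varepsilon^2+O(\varepsilon^2/n)\le\Phi_{\gamma_h}(\bar z).
$$
Let $Z$ be the compact set of probability vectors $z$ in which all $x_{s_i}$ are equal, all $y_j$ are equal, and every coordinate lies in $[0.9/n,1.1/n]$. We have shown that $\Lambda\le6\max_Z\Phi_{\gamma_h}$.

*The matching construction.* Fix $z\in Z$. Let each $\Gamma_j$ consist of the segment $\{0,\dots,m\}$ of $\mathbf N$ and $m$ further vertices lying in no links. Give vertex $b$ of the segment the weight $(\theta/a)x_b^*$. By (7), this uses total weight at most $1.21/(1.8n)<0.9/n\le y$. Spread the rest of the weight $y$ equally over the $m$ further vertices.

By (9), as $m\to\infty$ each $L_j$ tends to $\frac52ay^2+\theta^2\gamma_h/(2a)$. Therefore
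$$
\Lambda=6\max_{z\in Z}\Phi_{\gamma_h}(z).
$$
The function $\gamma\mapsto6\max_Z\Phi_\gamma$ is semialgebraic over $\mathbb Q$. It is strictly increasing, because the coefficient of $\gamma$ is positive on $Z$. Now (P4) gives (b). ∎

Fix such an $n$. For $r\ge3$, put $\kappa=\frac{27\,r!}{6\,r^r}$.

**Lemma 9.** For every $r\ge3$, we have $\kappa\Lambda\in\Pi_{\rm fin}^{(r)}$.

*Proof.* An *$r$-model* is obtained from a model by adding one fixed set $Y$ of $r-3$ new vertices to every edge. Consider a weighting of an $r$-model with positive value. By the AM–GM inequality, its value is at most $\kappa$ times the value of its normalised restriction to the model. Equality holds when each vertex of $Y$ has weight $1/r$. So the Lagrangians of $r$-models have supremum $\kappa\Lambda$. By Lemma 8(a) we also have:

> $(*)$ A weighting of an $r$-model with value greater than $\kappa(\Lambda-n^{-3})$ gives positive weight to each vertex of $S\cup Y$ and to each class $W_j$.

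Let $\mathcal C$ be the class of $r$-graphs that embed as subgraphs in some $r$-model.

**Claim.** There is $M_0$ such that every $r$-graph $H$ that covers pairs and has $\lambda(H)>\kappa\Lambda$ contains a subgraph on at most $M_0$ vertices that is not in $\mathcal C$.

*Proof of the claim.* Take $m_0$ independent samples from an optimal weighting of $H$. Their empirical distribution has expected value $\lambda(H)(m_0)_r/m_0^r$. So, for a large $m_0$ independent of $H$, there is a set $U$ with
$$|U|\le m_0,\qquad \lambda(H[U])>\kappa(\Lambda-n^{-3}).$$

An embedding in an $r$-model gives each vertex a *role*: either the vertex of $S\cup Y$ to which it is sent, or the index of the class $W_j$ containing its image. By $(*)$, under any embedding of $H[U]$, every role occurs in $U$.

Put $\ell'=\max(\ell,r)$. Call an assignment of roles to $U$ *extendable* if, for every set $T\subseteq V(H)$ with $|T|\le\ell'$, it is induced by some embedding of $H[U\cup T]$ in an $r$-model.

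There are at most $(n+r)^{m_0}$ assignments. If none is extendable, take $U$ together with one offending set $T$ for each assignment. This set induces a subgraph outside $\mathcal C$, with at most $M_0:=m_0+\ell'(n+r)^{m_0}$ vertices, as required.

Suppose instead that some assignment is extendable. We show that $H\in\mathcal C$, which contradicts $\lambda(H)>\kappa\Lambda$. Call the embeddings that induce this assignment *compatible*. Use the assignment to identify $S\cup Y$ with a subset of $U$. Put $W=V(H)\setminus(S\cup Y)$, and for each $j\in\mathbb Z_k$ choose $u_j\in U$ with role $j$.

Taking $T$ to be an edge shows that every edge of $H$ contains $Y$ and meets $S$. Since $H$ covers pairs, each pair $v,w\in W$ lies in an edge $Y\cup\{s(vw),v,w\}$ with $s(vw)\in S$. Fix one such edge for each pair.

By (E3) and (E4), a compatible embedding defined on $v$ and $w$ puts them in the same class exactly when $s(vw)\notin X$. Comparing with the vertices $u_j$ shows that the class of each $v\in W$ is the same under all compatible embeddings defined on $v$. This partitions $W$ into sets $W_j$. Likewise, if $v,w\in W_j$ and $s(vw)=s_i$, then every compatible embedding defined on this pair gives it the unique label $c$ with $i-j\in C_c$. Give $vw$ this label.

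Declare $v\in W$ a root if $Y\cup\{p,q,v\}$ is an edge of $H$. Compatible embeddings send roots to roots. We now have a labelled graph $\Gamma_j$ on each $W_j$. Each of its induced subgraphs on at most $\ell$ vertices embeds in a member of $\mathcal K$, and hence in $\mathbf N$. So $\Gamma_j\in\mathcal K$.

Finally, each edge of $H$ lies in the domain of a compatible embedding, and that embedding preserves classes and labels. Together with the definition of roots, this shows that the edge belongs to the $r$-model built from the $\Gamma_j$. So $H\in\mathcal C$, and the claim is proved.

For every $r$-graph $J\notin\mathcal C$ on at most $M_0$ vertices, cover all pairs of $V(J)$. Let $\mathcal F$ be the resulting finite family.

A homomorphism from a member of $\mathcal F$ is injective on the corresponding $J$. So every $r$-model is $\mathcal F$-hom-free, and $\pi(\mathcal F)\ge\kappa\Lambda$.

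Conversely, let $\lambda(H)>\kappa\Lambda$. By (P2) we may assume that $H$ covers pairs. By the claim, $H$ contains some such $J$, and the inclusion extends to a homomorphism from a member of $\mathcal F$. By (P1), $\pi(\mathcal F)\le\kappa\Lambda$. ∎

## 6. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Fix $r\ge3$ and $d\ge1$. By Lemmas 8 and 9, each $\gamma_h$ is interalgebraic with an element of $\Pi_{\rm fin}^{(r)}$. By Theorem 2 and Lemma 4(c), that element is interalgebraic with an element of $\Pi_1^{(r)}$. By Lemma 6, these $d$ elements of $\Pi_1^{(r)}$ are algebraically independent. Since $d$ is arbitrary, a maximal algebraically independent subset of $\Pi_1^{(r)}$ is infinite. ∎

*Proof of Corollary 3.* Part (a) follows from Theorem 2 and Lemma 4(c).

For (b) we use [8, Theorem 1.2]. It gives a rational $\tau_r$ and a computable map from binary words $\beta$ to finite families $\mathcal F_\beta$ of $r$-graphs. These satisfy $\pi(\mathcal F_\beta)=\tau_r$ if and only if a fixed universal Turing machine does not halt on $\beta$.

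Fix a nonhalting word $\beta_0$. Given $\beta$, let $s$ bound the orders of the members of $\mathcal F_\beta$ and $\mathcal F_{\beta_0}$. Condition (1) is decidable by Tarski's theorem, so we can search for a $t$ that satisfies it. The construction in Section 3 is a finite enumeration. It produces single $r$-graphs with densities $f_t(\pi(\mathcal F_\beta))$ and $f_t(\tau_r)$. Since $f_t$ is injective, these are equal exactly when the machine does not halt on $\beta$. ∎

## References

1. J. Ai, L. Ding, H. Liu and H. Yang, *Tree suspensions and transfer functions for single degree Turán spectra*, arXiv:2607.06518.
2. N. Alon, I. Dinur, E. Friedgut and B. Sudakov, *Graph products, Fourier analysis and spectral techniques*, Geom. Funct. Anal. 14 (2004), 913–940.
3. R. Baber and J. Talbot, *New Turán densities for 3-graphs*, Electron. J. Combin. 19(2) (2012), P22.
4. P. Frankl and V. Rödl, *Hypergraphs do not jump*, Combinatorica 4 (1984), 149–159.
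5. E. Friedgut, G. Kalai and A. Naor, *Boolean functions whose Fourier transform is concentrated on the first two levels*, Adv. Appl. Math. 29 (2002), 427–437.
6. N. Kamčev, S. Letzter and A. Pokrovskiy, *The Turán density of tight cycles in three-uniform hypergraphs*, Int. Math. Res. Not. (2024).
7. P. Keevash, *Hypergraph Turán problems*, in Surveys in Combinatorics 2011, Cambridge University Press.
8. H. Li and X. Liu, *Turing universality, computability, and incompleteness in hypergraph Turán theory*, arXiv:2609.04295.
9. Li, Liu and Liu, *Transcendence and undecidability in hypergraph Turán densities*, 2026, as cited in [8].
10. X. Liu and O. Pikhurko, *Hypergraph Turán densities can have arbitrarily large algebraic degree*, J. Combin. Theory Ser. B 161 (2023), 407–416.
11. O. Pikhurko, *On possible Turán densities*, Israel J. Math. 201 (2014), 415–454.
12. A. F. Sidorenko, *The maximal number of edges in a homogeneous hypergraph that does not contain prohibited subgraphs*, Mat. Zametki 41 (1987).
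13. B. Wu, *An irrational Turán density via hypergraph Lagrangian densities*, Electron. J. Combin. 29(3) (2022), P3.62.
14. Y. Xiao and H. Yang, *Prescribed number fields in single degree Turán spectra*, arXiv:2611.41011.
15. Z. Yan and Y. Peng, *An irrational Lagrangian density of a single hypergraph*, arXiv:2112.14935.
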